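\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{times}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\def\free{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\onto{\twoheadrightarrow}
\def\hilb{\mathsf{h}}
\def\loc{\mathcal{O}}
\def\rig{\mathcal{R}}
\def\mm{\mathfrak{m}}

\newcommand{\term}[1]{\emph{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Krull dimension over hyperbolic groups]{Krull dimension for
  limit groups over three-manifold groups and locally quasiconvex groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  Louder proved that varieties over a free group have finite Krull
  dimension. We prove the same for varieties over any word-hyperbolic
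  three-manifold group, and over any virtually special, locally
  quasiconvex hyperbolic group. Rigid subgroups, which do not occur in
  the free case, are controlled by the Hilbert--Samuel function of the
  representation variety at the trivial representation. Splittings are
  controlled by a length function on Alexander modules.
\end{abstract}

\maketitle

\section{Introduction}

The solutions in $\Gamma^n$ of a system of equations over a group
$\Gamma$ form an algebraic set. As in classical algebraic geometry,
such a set is studied through its coordinates: its coordinate group is
the quotient of the free group $\free_n$ by all the words which vanish
on it. When $\Gamma$ is hyperbolic, every algebraic set is a finite
union of irreducible ones, and the coordinate groups of irreducible
sets are the limit groups over $\Gamma$ \cite{Sel09,RW19}. An
inclusion of irreducible sets corresponds to an epimorphism of limit
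groups in the other direction.

\begin{definition}[Limit group; Chain]
  A finitely generated group $L$ is a \term{$\Gamma$--limit group} if
  every finite subset of $L\setminus\{1\}$ survives under some
  homomorphism $L\to\Gamma$. A \term{chain} of length $k$ is a
  sequence $L_0\onto L_1\onto\dotsb\onto L_k$ of epimorphisms, none of
  them injective. We say that $\Gamma$ has \term{finite Krull
    dimension} if, for each $n$, chains of $n$--generated
  $\Gamma$--limit groups have bounded length.
\end{definition}

Over a hyperbolic group there are no infinite chains, but this gives
no uniform bound. Answering a question of Sela, Louder proved that
free groups have finite Krull dimension \cite{Lou12}. His first step
was to bound the lengths of strict resolutions by the dimensions of
representation varieties \cite{Lou07}. He comments on the difficulty
of extending the theorem to hyperbolic groups in \cite[\S2]{Lou08},
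and Fujiwara and Sela take finite Krull dimension as a hypothesis in
their study of growth rates \cite[Proposition~4.3]{FS23}.

A limit group over a free group can be cut along cyclic subgroups
until nothing is left. Over a hyperbolic group the cutting stops at
rigid subgroups of $\Gamma$. Further down a chain these may fail to
embed, their images may split, and new rigid subgroups may appear. We
overcome this for two large classes of groups. Here \term{virtually
  special} means that a finite index subgroup embeds in a finitely
generated right-angled Artin group, and \term{locally quasiconvex}
means that all finitely generated subgroups are quasiconvex.

\begin{theorem}[Finite Krull dimension]
  \label{main}
  Let $\Gamma$ be a word-hyperbolic group which is either
  \begin{enumerate}
  \item the fundamental group of a compact three-manifold, or
  \item virtually special and locally quasiconvex.
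  \end{enumerate}
  For every $n$ there is a constant $D=D(\Gamma,n)$ such that if
  $L_0\onto\dotsb\onto L_k$ is a chain of $n$--generated
  $\Gamma$--limit groups, then $k\leq D$.
\end{theorem}

The first class contains the fundamental groups of all closed
hyperbolic three-manifolds. The second contains free groups, so we
obtain a short proof of Louder's theorem. It also contains the
one-relator groups with torsion and those whose relator has
primitivity rank greater than two \cite{Wis21,Lin22,Lin25}. Equations
with coefficients are covered as well, since one may add generators of
$\Gamma$ to the $n$ variables. We know of no earlier published result
of this kind for a hyperbolic group which is not virtually a limit
group over a free group.

Both cases come from one criterion, which refers only to the subgroups
of $\Gamma$. Roughly, $\Gamma$ is \term{rank-finite} if its subgroups
of a given rank are boundedly accessible over cyclic groups, and the
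rigid ones have finitely many Malcev completions. See
Definition~\ref{rankfinite}.

\begin{theorem}
  \label{criterion}
  A virtually special hyperbolic group with a rank-finite subgroup of
  finite index has finite Krull dimension.
\end{theorem}

The outline of the proof is borrowed from \cite{Lou12}. One pushes the
vertex groups of a splitting down the chain, shows by induction that
their images stabilize, and interleaves the chain with graphs of
groups built from the stable images. The two main steps are done
differently. For the induction we use the Hilbert--Samuel function of
$\Hom(G,\GL_d)$ at the trivial representation. It drops along a chain,
it does not increase on passing to a vertex group, and it takes values
in a well-ordered set (Section~\ref{sec:deform}). To bound the
interleaved sequence we measure its Alexander modules, taken relative
to the rigid subgroups, over the completed group algebra of a
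nilpotent quotient (Section~\ref{sec:count}). This replaces the
alignment of JSJ decompositions and the adjunction of roots in
\cite{Lou12}.

\section{Splittings and hierarchies}

Throughout, \term{cyclic} means trivial or infinite cyclic, and
$b_1(G)=\dim H_1(G;\Q)$.

\begin{definition}[Rigid; Hierarchy]
  A finitely generated nonabelian group is \term{rigid} if it fixes a
  point whenever it acts on a tree with cyclic edge stabilizers.

  A \term{hierarchy} of $G$ is a finite rooted tree of finitely
  generated subgroups, called \term{nodes}, with $G$ at the root. Each
  leaf is abelian or rigid. Each other node $V$ comes with a splitting
  $V=A*_CB$ or $V=A*_C$ over a cyclic group $C$, and its children are
  the vertex groups. The hierarchy has \term{size at most $s$} if it
  has at most $s$ nodes and each node is $s$--generated.
\end{definition}

A rigid subgroup of $G$ is conjugate into a rigid leaf of any
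hierarchy of $G$.

\begin{definition}[Rank-finite]
  \label{rankfinite}
  A torsion-free group is \term{rank-finite} if, for every $r$,
  \begin{enumerate}
  \item its $r$--generated subgroups have hierarchies of bounded size,
    and
  \item its rigid $r$--generated subgroups have only finitely many
    Malcev completions, up to isomorphism.
  \end{enumerate}
\end{definition}

This property passes to subgroups. By the theorems of Grushko and
Kurosh it also passes to finite free products.

\begin{lemma}
  \label{reduction}
  It suffices to prove Theorem~\ref{criterion} when $\Gamma$ is a
  rank-finite hyperbolic subgroup of $\GL_d(\Z[y])$ whose elements are
  congruent to the identity modulo $y$.
\end{lemma}

\begin{proof}
  Right-angled Artin groups embed in right-angled Coxeter groups, so
  $\Gamma$ has a rank-finite normal subgroup $\Gamma_0$ of finite
  index which lies in a finitely generated right-angled Coxeter group.
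  Let a Coxeter generator $a$ act on the free $\Z[y]$--module with
  basis $\{e_b\}$, indexed by the generators, as follows. It negates
  $e_a$, fixes $e_b$ if $b\neq a$ commutes with $a$, and otherwise
  sends $e_b$ to $e_b+2ye_a$. At $y=1$ this is the faithful
  representation of Tits, and at $y=0$ it has finite image. After
  shrinking $\Gamma_0$, it therefore has the required form.

  Let $L_0\onto\dotsb\onto L_k$ be a chain of $\Gamma$--limit groups,
  with $L_0$ a quotient of $\free_n$. Let $\Phi<\free_n$ be the
  intersection of the kernels of all homomorphisms
  $\free_n\to\Gamma/\Gamma_0$, a subgroup of finite index. Its image
  $\Phi_i$ in $L_i$ is a $\Gamma_0$--limit group of bounded rank. If
  $\Phi_i\onto\Phi_{i+1}$ is injective then
  $[L_{i+1}:\Phi_{i+1}]<[L_i:\Phi_i]$, and this happens boundedly
  often. So a bound for $\Gamma_0$ gives one for $\Gamma$.
\end{proof}

Until Section~\ref{sec:examples} we fix $\Gamma$ and $d$ as in
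Lemma~\ref{reduction}, and ``limit group'' means $\Gamma$--limit
group. Reducing modulo powers of $y$ shows that limit groups are
residually torsion-free nilpotent. In particular a nontrivial limit
group maps onto $\Z$, and a limit group with $b_1=1$ is cyclic. A
nonabelian limit group has a nonabelian image in $\Gamma$, so it is
not nilpotent.

We need acylindrical accessibility in the following form
\cite{Sel97,Wei02,Wei15}. There is a function $w(r)$ such that a
minimal $2$--acylindrical splitting of a freely indecomposable
$r$--generated group over infinite cyclic groups has at most $w(r)$
edges, and its vertex groups are $w(r)$--generated. The next proof is
a version of the dimension count in \cite[\S\S5--6]{Lou07}.

\begin{theorem}
  \label{hierarchies}
  There is a function $s(r)$ such that every $r$--generated limit
  group has a hierarchy of size at most $s(r)$ whose rigid leaves
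  embed in $\Gamma$.
\end{theorem}

\begin{proof}
  We may assume that $\Gamma$ is nonabelian. By a theorem of
  Kharlampovich and Myasnikov \cite{KM12}, a limit group $L$ embeds in
  the last term of a sequence
  \[
    \Gamma=T_0<T_1<\dotsb<T_m,\qquad
    T_l=T_{l-1}*_{C_l}(C_l\times\Z^{k_l}),
  \]
  where $C_l$ is the centralizer in $T_{l-1}$ of a nontrivial element.
  Performing all extensions of conjugate centralizers at once, we may
  take each $C_l$ to be infinite cyclic. The group $C_l$ is malnormal
  in $T_{l-1}$, and every finite subset of $T_l$ embeds under some
  retraction $T_l\to T_{l-1}$ \cite{BMR02}. Hence $T_l$ embeds in an
  ultrapower of $T_{l-1}$, extending the diagonal embedding. Let $E_0$
  be the algebraic closure of $\Q(y)$ and let $E_l$ be the
  corresponding ultrapower of $E_{l-1}$. These fields are
  algebraically closed, and
  \[
    T_l<\GL_d(E_l),\qquad T_l\cap\GL_d(E_{l-1})=T_{l-1}.
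  \]

  Let $X$ be a matrix whose entries are algebraically independent over
  $E_m$. For $V<T_m$, let $\delta(V)$ be the transcendence degree over
  $E_0$ of the field generated by the entries of $XVX^{-1}$. It is
  monotone in $V$, and $\delta(L)\leq d^2r$ if $L$ is $r$--generated.
  It is invariant under conjugation in $T_m$, because $X\mapsto Xg$
  defines an automorphism of $E_m(X)$ over $E_m$. Moreover,
  \begin{equation}
    \label{drop}
    \delta(V\cap T_{l-1})<\delta(V)
    \quad\text{if }V<T_l\text{ and }V\not<T_{l-1}.
  \end{equation}
  Indeed, otherwise the entries of each $v\in V$ would be algebraic
  over $E_{l-1}(X)$. Since they lie in $E_m$, they would be algebraic
  over $E_{l-1}$, and so $v\in T_{l-1}$.

  We show, by induction on $\delta(V)$, that a finitely generated
  $V<T_m$ has a hierarchy of the required kind whose size is bounded
  in terms of $\delta(V)$ and the rank of $V$. By Grushko's theorem we
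  may assume that $V$ is freely indecomposable. If $V$ is abelian
  there is nothing to prove, and if it is conjugate into $\Gamma$ we
  use rank-finiteness. Otherwise conjugate $V$ into $T_l$ with $l$ as
  small as possible. Then $V$ fixes no point in the Bass--Serre tree
  of $T_l$. Its minimal subtree gives a $2$--acylindrical splitting
  over infinite cyclic groups. The number of edges and the ranks of
  the vertex groups are bounded, and by \eqref{drop} each vertex group
  is abelian or has smaller $\delta$. Cut the edges one at a time and
  apply the inductive hypothesis.
\end{proof}

\section{Deforming the trivial representation}
\label{sec:deform}

In \cite{Lou07} a limit group is measured by the dimension of certain
components of its representation variety. We use the whole germ of
that variety at one point. For the deformation theory behind the next
definition see \cite{GM88}.

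\begin{definition}[Hilbert function]
  Let $G$ be finitely generated. Let $\loc(G)$, with maximal ideal
  $\mm$, be the completed local ring of the $\Q$--scheme
  $\Hom(G,\GL_d)$ at the trivial representation. The \term{Hilbert
    function} of $G$ is
  \[
    \hilb_G(k)=\dim_\Q\loc(G)/\mm^k,\qquad k\geq1.
  \]
  We write $\leq$ for the pointwise order on such functions and
  $\preceq$ for the lexicographic order, which refines it.
\end{definition}

Concretely, $\loc(G)$ is a power series ring, with $d^2$ variables for
each generator of $G$, modulo the matrix entries of the relations. If
$S$ is a local Artin $\Q$--algebra with residue field $\Q$, then local
homomorphisms $\loc(G)\to S$ correspond to homomorphisms
$G\to1+M_d(\mm_S)$. The target is a uniquely divisible nilpotent
group, so $\loc(G)$ depends only on the Malcev completion of $G$. In
particular, the rigid $r$--generated subgroups of $\Gamma$ have
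finitely many Hilbert functions.

\begin{lemma}
  \label{basic}
  Let $f\colon G\to G'$ be a homomorphism of finitely generated
  groups.
  \begin{enumerate}
  \item $\hilb_G(2)=1+d^2b_1(G)$, and $\hilb_G\leq\hilb_{\free_n}$ if
    $b_1(G)\leq n$.
  \item If $f$ is onto on $H_1(-;\Q)$ then $\hilb_{G'}\leq\hilb_G$,
    with equality only if $\loc(G)\to\loc(G')$ is an isomorphism.
  \item If $f$ is bijective on $H_1(-;\Q)$ and onto on $H_2(-;\Q)$,
    then it induces an isomorphism of Malcev completions, and
    $\hilb_{G'}=\hilb_G$.
  \item If $G$ is a limit group and $f$ is onto but not injective,
    then $\hilb_{G'}\prec\hilb_G$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The tangent space of $\loc(G)$ is $\Hom(G,M_d(\Q))$, which gives
  (1). In (2) the induced map of tangent spaces is injective, so
  $\loc(G)\to\loc(G')$ is onto. If the Hilbert functions agree then
  the kernel lies in $\bigcap\mm^k=0$. Part (3) is Stallings' theorem
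  \cite{Sta65}. For (4), choose a homomorphism $G\to\Gamma$ which is
  nontrivial on the kernel of $f$. It remains so modulo $y^k$ for
  large $k$. This gives a map $\loc(G)\to\Q[y]/(y^k)$ which does not
  factor through $\loc(G')$. Now use (2).
\end{proof}

A vertex group may have the same first Betti number as the whole
group, and there need be no homomorphism from the whole group to it.
The Hilbert functions can be compared nevertheless.

\begin{lemma}
  \label{children}
  If $V$ is a node in a hierarchy of a limit group $L$, then
  $\hilb_V\leq\hilb_L$. In particular $b_1(V)\leq b_1(L)$.
\end{lemma}

\begin{proof}
  We show that $\hilb_A\leq\hilb_V$ when $A$ is a child of $V$. Put
  $e=d^2$. If $V=A*_C$, then $V$ is obtained from $A$ by adding one
  generator and at most one relation. If $V=A*_CB$ with $B\neq1$, then
  mapping $B$ onto $\Z$ gives a quotient of $V$ of the same form. So
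  $\loc(V)$ maps onto a ring
  \[
    S/(f_1,\dotsc,f_e),\qquad S=\loc(A)[[z_1,\dotsc,z_e]],
    \qquad f_j\in\mm_S.
  \]
  For $\epsilon\in\Q$ let $J_\epsilon$ be the ideal generated by the
  elements $f_j+\epsilon z_j$. Fix $k$. The dimension of
  $S/(J_\epsilon+\mm_S^k)$ is the corank of a matrix depending
  linearly on $\epsilon$, so for all but finitely many $\epsilon$ it
  is at most its value at $\epsilon=0$. That value is at most
  $\hilb_V(k)$. For all but finitely many $\epsilon$, the Jacobian of
  the $f_j+\epsilon z_j$ with respect to the $z_j$ is invertible
  modulo $\mm_S$. Then $S/J_\epsilon\cong\loc(A)$ by the implicit
  function theorem, and the dimension in question is $\hilb_A(k)$.
\end{proof}

The last lemma of this section is well known in commutative algebra
\cite{Mac01,AP04}. We include the proof.

\begin{lemma}
  \label{wellorder}
  The Hilbert functions of finitely generated groups are well-ordered
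  by $\preceq$.
\end{lemma}

\begin{proof}
  Suppose that $\hilb_1\succ\hilb_2\succ\dotsb$. For each $k$ the
  value $\hilb_i(k)$ is eventually constant. Call the limit function
  $\hilb_\infty$, so that $\hilb_i\succ\hilb_\infty$ for all $i$. We
  may assume that $\hilb_i(2)$ is constant. Passing to associated
  graded rings and then to initial ideals, we find monomial ideals
  $J_i$ in a fixed polynomial ring such that $\hilb_i(k)$ counts the
  monomials of degree less than $k$ outside $J_i$. A subsequence of
  the $J_i$ converges, degree by degree, to a monomial ideal
  $J_\infty$ with counting function $\hilb_\infty$. As $J_\infty$ is
  finitely generated, it lies in $J_i$ for large $i$ in the
  subsequence. Then $\hilb_i\leq\hilb_\infty$, a contradiction.
\end{proof}

\section{After completing, counting}
\label{sec:count}

The goal of this section is to bound sequences of groups whose
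hierarchies survive in a common quotient. The groups in the sequence
need not be limit groups.

\begin{definition}[Admissible]
  A splitting $V=A*_CB$ in a hierarchy is a \term{root splitting} if
  $B$ is an infinite cyclic leaf and $C$ has finite index in $B$. A
  hierarchy of $P$ is \term{admissible} for a homomorphism $P\to L$ if
  all its leaves and edge groups embed in $L$, with the possible
  exception of the groups $B$ and $C$ in root splittings.
\end{definition}

\begin{theorem}
  \label{counting}
  There is a function $c(s,q)$ with the following property. Let
  $P_1\onto\dotsb\onto P_m\onto L$ be epimorphisms, with $L$ a limit
  group. Suppose that each $P_i$ has a hierarchy with at most $s$
  nodes which is admissible for $P_i\to L$, and that at most $q$
  Hilbert functions occur among all the rigid leaves. Then
  $\hilb_{P_i}\neq\hilb_{P_{i+1}}$ for at most $c(s,q)$ values of $i$.
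\end{theorem}

We first set up the coefficients. Let $\bar L$ be a finitely generated
torsion-free nilpotent group of Hirsch length $\eta$. Let $\Lambda$ be
the completion of $\Q\bar L$ at its augmentation ideal, and let $I$ be
the augmentation ideal of $\Lambda$. We use three standard facts.
\begin{itemize}
\item $\Lambda$ is flat over $\Q\bar L$ \cite{BD75}.
\item The logarithms of the elements of $\bar L$ span its Malcev Lie
  algebra inside $\Lambda$. The associated graded $\mathfrak g$ of
  this Lie algebra has dimension $\eta$, and $\gr\Lambda$ is the
  enveloping algebra $U=U(\mathfrak g)$ \cite{Qui68}.
\item Consequently $\Lambda$ is a local Noetherian domain. The
  $I$--adic filtration of a finitely generated module is separated,
  and on a submodule it induces the $I$--adic filtration up to a
  bounded shift \cite{LvO96}.
\end{itemize}
Modules are finitely generated left $\Lambda$--modules. Call a module
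$M$ \term{thin} if $\dim_\Q M/I^kM=O(k^{\eta-2})$ as $k\to\infty$. By
the third fact, thin modules are closed under submodules, quotients
and extensions.

\begin{lemma}
  \label{critical}
  If $1\neq u\in\bar L$, then every nonzero submodule of
  $\Lambda/\Lambda(u-1)$ has thin quotient and is not itself thin. If
  $u,v\in\bar L$ do not commute, then
  $\Lambda/(\Lambda(u-1)+\Lambda(v-1))$ is thin.
\end{lemma}

\begin{proof}
  The elements $u-1$ and $\log u$ differ by a unit, and have the same
  leading term $x\in\mathfrak g\setminus\{0\}$. Since $U$ is a domain,
  the associated graded of $\Lambda/\Lambda(u-1)$ is $U/Ux$. Filter
  $U/Ux$ again, by Poincar\'e--Birkhoff--Witt degree. The result is
  the polynomial ring $\operatorname{Sym}(\mathfrak g)/(x)$ in
  $\eta-1$ variables of positive weight. So $\Lambda/\Lambda(u-1)$
  grows like $k^{\eta-1}$ and is not thin. A nonzero submodule gives a
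  nonzero ideal in this polynomial ring, so the quotient is thin, and
  hence the submodule is not.

  If $u$ and $v$ do not commute then $\log u$ and $\log v$ span a
  plane. It contains two elements with independent leading terms
  $x,x'\in\mathfrak g$. The module in the second assertion then grows
  no faster than $\operatorname{Sym}(\mathfrak g)/(x,x')$.
\end{proof}

Call a module \term{$s$--filtered} if it has a filtration with at most
$s$ factors, each of which embeds in $\Lambda$ or in
$\Lambda/\Lambda(u-1)$ for some $u\neq1$. Submodules of $s$--filtered
modules are $s$--filtered.

\begin{lemma}
  \label{filtered}
  An $s$--filtered module has no nonzero thin submodule. In a sequence
  $K_1\onto K_2\onto\dotsb$ of $s$--filtered modules, fewer than
  $(s+1)^2$ of the maps fail to be injective.
\end{lemma}

\begin{proof}
  A nonzero submodule maps onto a nonzero submodule of one of the
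  factors, so the first assertion follows from Lemma~\ref{critical}.
  For a torsion module $T$, let $\ell(T)$ be the supremum of the
  number of factors which are not thin, over all finite filtrations of
  $T$. This is the length of $T$ modulo thin modules, and is additive
  in short exact sequences. Let $\rho_i$ be the rank of $K_i$ and
  $T_i$ its torsion submodule. Then $\rho_i\leq s$, and
  $\ell(T_i)\leq s$ by Lemma~\ref{critical}. Suppose that
  $K_i\onto K_{i+1}$ has kernel $N\neq0$. Either $\rho_{i+1}<\rho_i$,
  or else $N$ is torsion and $T_{i+1}=T_i/N$. In the second case
  $\ell(T_{i+1})<\ell(T_i)$, as $N$ is not thin. So the pair
  $(\rho_i,\ell(T_i))$ decreases lexicographically.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counting}]
  Since $L$ is residually torsion-free nilpotent, it has a
  torsion-free nilpotent quotient $\bar L$ with two properties. All
  the abelian leaves and edge groups which embed in $L$ also embed in
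  $\bar L$, and all the rigid leaves have nonabelian image. Unless
  stated otherwise, homology has coefficients in $\Lambda$. As usual,
  the relative homology of a homomorphism is that of a mapping
  cylinder.

  \emph{Step 1: the modules.} If a group $G$ maps to $\bar L$ with
  kernel $N$, then by Shapiro's lemma and flatness $H_k(G)$ is induced
  from $H_k(N;\Q)$. So $H_k(G)=0$ for $k>0$ when $G$ embeds in
  $\bar L$. For a rigid leaf $R$ we claim that
  \begin{equation}
    \label{rigidhomology}
    H_0(R)\text{ is thin},\qquad H_1(R)\neq0.
  \end{equation}
  The first statement is in Lemma~\ref{critical}. For the second,
  $N=\ker(R\to\bar L)$ is nontrivial because $R$ is not nilpotent, and
  $\Q\otimes_\Lambda H_1(R)=\Q\otimes N/[R,N]$. The group $N$ maps
  nontrivially to a factor of the rational lower central series of
  $R$, namely the one at the last term containing $N$. That factor is
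  torsion-free and central, so $\Q\otimes N/[R,N]\neq0$.

  Let $P$ be one of the $P_i$, let $\rig$ be its family of rigid
  leaves, and put $M(P)=H_1(P,\rig)$. We claim that
  \begin{equation}
    \label{relativehomology}
    H_2(P,\rig)=0,\qquad M(P)\text{ is $s$--filtered}.
  \end{equation}
  To see this work up the hierarchy, taking the homology of each node
  relative to the rigid leaves below it. At a leaf, other than the
  group $B$ of a root splitting, it vanishes in positive degrees. At a
  root splitting, with $B=\langle z\rangle$ and
  $C=\langle z^k\rangle$, the element $1+z+\dotsb+z^{k-1}$ is a unit
  of $\Lambda$. So $H_*(C)\cong H_*(B)$, and $V$ has the same relative
  homology as $A$. At any other splitting $H_1(C)=H_2(C)=0$, and
  $H_0(C)$ is $\Lambda$ or $\Lambda/\Lambda(u-1)$ with $u\neq1$. The
  Mayer--Vietoris sequence then shows that $H_2$ still vanishes, and
  that $H_1$ is an extension of a submodule of $H_0(C)$ by the sum of
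  the modules of the children. This proves \eqref{relativehomology}.

  Let $K(P)$ be the image of $H_1(P)$ in $M(P)$. It is $s$--filtered,
  and there are exact sequences
  \begin{gather}
    0\to\bigoplus_{R\in\rig}H_1(R)\to H_1(P)\to K(P)\to0,
    \label{first}\\
    0\to K(P)\to M(P)\to\bigoplus_{R\in\rig}H_0(R).
    \label{second}
  \end{gather}

  \emph{Step 2: matching the rigid leaves.} Consider one step
  $P\onto P'$ of the sequence. Each $R\in\rig$ embeds in $L$, hence in
  $P'$. Being rigid, it is conjugate into some leaf
  $\sigma(R)\in\rig'$. The surjection $H_1(P)\onto H_1(P')$ carries
  $H_1(R)$ into $H_1(\sigma(R))$, and so induces $K(P)\onto K(P')$. By
  Lemma~\ref{filtered} this is an isomorphism at all but fewer than
  $(s+1)^2$ steps. When it is an isomorphism, \eqref{first} shows that
  $\bigoplus_\rig H_1(R)$ maps onto $\bigoplus_{\rig'}H_1(R')$. By
  \eqref{rigidhomology}, $\sigma$ is then onto. The number of rigid
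  leaves is at most $s$. So, after cutting the sequence at a number of
  steps bounded in terms of $s$, we may assume that at every step
  $K(P)\cong K(P')$ and $\sigma$ is a bijection.

  \emph{Step 3: comparing Hilbert functions.} Fix such a step, write
  $R'=\sigma(R)$, and conjugate the $R'$ so that $R<R'$. Let $P^+$ be
  obtained from $P$ by amalgamating each $R'$ along $R$. Then
  $P\onto P'$ factors through $P^+$, and by excision
  \[
    H_*(P^+,\rig')=H_*(P,\rig),\qquad
    H_*(P^+,P)=\bigoplus_{R\in\rig}H_*(R',R).
  \]
  The kernel of $M(P)\to M(P')$ meets $K(P)$ trivially. By
  \eqref{second} and \eqref{rigidhomology} it is thin, so by
  Lemma~\ref{filtered} it is zero. The exact sequence
  \[
    0=H_2(P',\rig')\to H_2(P',P^+)\to M(P)\to M(P')
  \]
  now gives $H_2(P',P^+)=0$. Since $P\to P'$ and $P^+\to P'$ are onto,
  their relative homology vanishes in degrees $0$ and $1$. From
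  \[
    H_2(P',P^+)\to H_1(P^+,P)\to H_1(P',P)
  \]
  we obtain $H_1(R',R)=0$ for each $R$. Also $H_0(R',R)=0$.

  If a nonnegative complex of free $\Lambda$--modules has no homology
  in degrees at most $k$, then it is split exact in that range, and
  the same holds after tensoring with $\Q$. Therefore
  \[
    H_k(P',P^+;\Q)=0\quad(k\leq2),\qquad H_1(R',R;\Q)=0.
  \]
  By Lemma~\ref{basic}, $\hilb_{P'}=\hilb_{P^+}$ and
  $\hilb_{R'}\leq\hilb_R$. Suppose that $\hilb_{R'}=\hilb_R$ for all
  $R$. Then $\loc(R)\cong\loc(R')$, so every homomorphism from $R$ to
  a group $1+M_d(\mm_S)$ extends uniquely to $R'$. Hence
  $\loc(P)\cong\loc(P^+)$, and $\hilb_P=\hilb_{P'}$.

  The bijections $\sigma$ arrange the rigid leaves in at most $s$
  sequences. Along each of them the Hilbert function is nonincreasing
  and takes at most $q$ values. So $\hilb_P\neq\hilb_{P'}$ at no more
  than $sq$ steps in each of the pieces produced in Step~2.
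\end{proof}

\section{Application to chains of limit groups}

We now combine the last three sections. If $V<L_i$ is a subgroup of
one term of a chain, then $V_j$ denotes its image in $L_j$, for $j>i$.

\begin{proof}[Proof of Theorem~\ref{criterion}]
  Say that a Hilbert function $\hilb$ is \term{good} if, for every
  $r$, there is a bound on the lengths of chains of $r$--generated
  limit groups whose first term $L_0$ has $\hilb_{L_0}\preceq\hilb$.
  It suffices to show that all Hilbert functions are good. If not,
  then by Lemma~\ref{wellorder} there is a least $\hilb$ which is not
  good. Write $\hilb(2)=1+d^2n$. Then $n\geq1$, since a limit group
  with $b_1=0$ is trivial.

  For some $r$ there are arbitrarily long chains
  $L_1\onto\dotsb\onto L_m$ of $r$--generated limit groups with
  $\hilb_{L_i}\prec\hilb$ for all $i$. The inequality is made strict
  by discarding the first term and using Lemma~\ref{basic}(4). Give
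  each $L_i$ a hierarchy of size at most $s=s(r)$, as in
  Theorem~\ref{hierarchies}. By Lemma~\ref{children}, every node $V$
  has $\hilb_V\prec\hilb$ and $b_1(V)\leq n$.

  \emph{Step 1: stable nodes.} Passing to subchains, we may assume
  that all the hierarchies have the same shape, so that their nodes
  correspond. Color a triple $i<j<k$ by recording, for each node $V$
  of $L_i$,
  \begin{itemize}
  \item whether $V_j\onto V_k$ is an isomorphism,
  \item whether $b_1(V_j)=n$, and
  \item if $V$ is not a leaf, whether the edge group of its splitting
    has trivial image in $L_j$.
  \end{itemize}
  By Ramsey's theorem we may assume that all triples have the same
  color, while $m$ is still as large as we like. Put $L=L_{m-1}$ and
  consider only $i\leq m-2$. Call a node $V$ of $L_i$ \term{stable} if
  the first answer is yes. In that case $V_{i+1}$ embeds in $L$. Note
  also that an edge group of $L_i$ either embeds in $L$ or dies
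  already in $L_{i+1}$.

  We claim that, for large $m$, an unstable node $V$ of $L_i$ is not a
  leaf and has $b_1(V_{i+1})=n$. By homogeneity we may take $i=1$.
  Then $V_2\onto\dotsb\onto V_m$ is a chain of $s$--generated limit
  groups, and it is enough to bound its length in each excluded case.
  If $b_1(V_2)<n$ then $\hilb_{V_2}\leq\hilb_{\free_{n-1}}\prec\hilb$,
  and $\hilb_{\free_{n-1}}$ is good. If $V$ is abelian then the length
  is at most $s$. If $V$ is a rigid leaf then
  $\hilb_{V_2}\leq\hilb_V\prec\hilb$. By rank-finiteness there are
  only finitely many possibilities for $\hilb_V$, and each is good.
  This proves the claim.

  \emph{Step 2: interleaving.} For each node $V$ of $L_i$ we construct
  a torsion-free group $P(V)$ and a factorization
  \[
    V\onto P(V)\onto V_{i+1}
  \]
  of the natural map, together with a hierarchy of $P(V)$ which is
  admissible for $P(V)\to L$. If $V$ is stable, put $P(V)=V_{i+1}$.
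  This group embeds in $L$, and we give it a hierarchy from
  Theorem~\ref{hierarchies}. If $V$ is unstable then it splits as
  $A*_CB$ or $A*_C$, and we assume the construction done for its
  children. There are three cases.

  Suppose that $C$ embeds in $L$ and is nontrivial. Then it embeds in
  the groups constructed for the children, since these map to $L$. Put
  $P(V)=P(A)*_CP(B)$ or $P(V)=P(A)*_C$.

  Suppose that $C$ dies in $L_{i+1}$ and the children are stable. Then
  $C$ dies in the groups constructed for them. Put $P(V)=P(A)*P(B)$ or
  $P(V)=P(A)*\Z$.

  Finally, suppose that $C$ dies in $L_{i+1}$ and some child, say $A$,
  is unstable. By Step~1, $b_1(A_{i+1})=n$. The splitting is not an
  HNN extension, for then $V$ would map onto $A_{i+1}*\Z$, whereas
  $b_1(V)\leq n$. So $V=A*_CB$, and
  \[
    n\geq b_1(V)\geq b_1(A)+b_1(B)-b_1(C)\geq n+b_1(B)-b_1(C).
  \]
  Hence either $B$ is trivial, or $B$ is infinite cyclic and $C$ has
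  finite index in it. In both cases $B$ dies in $L_{i+1}$. If $C$ dies
  in $P(A)$, put $P(V)=P(A)$ and send $B$ to the identity. Otherwise
  $C$ embeds in the torsion-free group $P(A)$, and we put
  $P(V)=P(A)*_CB$. This is a root splitting, so admissibility is
  preserved.

  \emph{Step 3: the bound.} Let $P_i=P(L_i)$. We have epimorphisms
  \[
    L_1\onto P_1\onto L_2\onto P_2\onto\dotsb\onto P_{m-2}\onto L.
  \]
  The hierarchy of $P_i$ has a number of nodes bounded in terms of
  $r$. Its rigid leaves are subgroups of $\Gamma$ of rank bounded in
  terms of $r$, so they have boundedly many Hilbert functions. By
  Theorem~\ref{counting}, $\hilb_{P_i}\neq\hilb_{P_{i+1}}$ for
  boundedly many $i$. But Lemma~\ref{basic} gives
  \[
    \hilb_{P_i}\succeq\hilb_{L_{i+1}}\succ\hilb_{L_{i+2}}
    \succeq\hilb_{P_{i+2}}
  \]
  for every $i\leq m-4$. Thus $m$ is bounded, a contradiction.
\end{proof}

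\section{Rank-finiteness}
\label{sec:examples}

It remains to check the hypothesis of Theorem~\ref{criterion} for the
groups in Theorem~\ref{main}. We use the strong accessibility theorem
of Louder and Touikan \cite{LT17}, which says in particular that every
torsion-free hyperbolic group has a hierarchy in our sense.

\begin{lemma}
  \label{lqc}
  A torsion-free locally quasiconvex hyperbolic group is rank-finite.
\end{lemma}

\begin{proof}
  By Kapovich and Weidmann \cite[Corollary~1.5]{KW04}, it has finitely
  many conjugacy classes of noncyclic, freely indecomposable
  $r$--generated subgroups. These include the rigid ones. Each is
  hyperbolic and so has a hierarchy. Grushko's theorem deals with the
  remaining $r$--generated subgroups.
\end{proof}

A fibered hyperbolic three-manifold has infinitely many covers of
bounded rank, and their fundamental groups are all rigid. This is why
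Definition~\ref{rankfinite} counts Malcev completions and not groups.

\begin{lemma}
  \label{fibered}
  Let $\Gamma$ be the fundamental group of a closed orientable
  hyperbolic three-manifold which fibers over the circle. Then
  $\Gamma$ is rank-finite.
\end{lemma}

\begin{proof}
  By tameness \cite{Ago04,CG06} and the covering theorem \cite{Can96},
  a finitely generated subgroup of infinite index is either
  quasiconvex or a virtual fiber. In either case it is hyperbolic.
  There are finitely many conjugacy classes of noncyclic, freely
  indecomposable $r$--generated subgroups of infinite index
  \cite[Theorem~1.7]{KW04}, so these are handled as in
  Lemma~\ref{lqc}. Subgroups of finite index are closed aspherical
  three-manifold groups, and so are rigid. We must show that the
  $r$--generated ones have finitely many Malcev completions.

  Suppose that $G_1,G_2,\dotsc$ are $r$--generated subgroups of finite
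  index with pairwise distinct completions. The manifolds
  $\mathbb H^3/G_i$ are distinct, and have bounded rank and
  injectivity radius bounded below. By Biringer and Souto
  \cite[Proposition~6.1]{BS11}, for suitable base points a subsequence
  converges geometrically to a product $\Sigma\times\mathbb R$ with
  $\Sigma$ a closed surface and both ends degenerate. After
  conjugating the $G_i$ in $\Gamma$ we may lift the base points to a
  compact set. A further subsequence of the $G_i$ then converges, as
  subsets of $\Gamma$, to a doubly degenerate surface group. This
  group is finitely generated, so it lies in $G_i$ for large $i$, and
  by the covering theorem it is a virtual fiber.

  We may therefore assume that all the $G_i$ contain a closed surface
  group $S$ whose normalizer has finite index in $\Gamma$ and is
  virtually $S\rtimes\Z$. Let $N$ be the commensurator of $S$ in
  $\Gamma$. Replacing $S$ by the intersection of its finitely many
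  $N$--conjugates, we may assume that $S$ is normal in $N$. Then $N/S$
  is virtually $\Z$.

  If $g\notin N$, then $S^g\cap N$ has infinite image in $N/S$.
  Otherwise a finite index subgroup of $S^g$ would lie in $S$,
  necessarily with finite index, and $g$ would commensurate $S$. So
  $\langle S,S^g\rangle$ has finite index in $\Gamma$. As $S$ has
  finitely many conjugates, only finitely many of the $G_i$ are not
  contained in $N$.

  Now let $S<G<N$ with $G$ of finite index. Choose $t\in N$ generating
  an infinite cyclic normal subgroup of $N/S$, and put
  $N_k=\langle S,t^k\rangle\lhd N$. Choose $e\geq1$ such that
  $\zeta^e=1$ for every root of unity $\zeta$ which is an eigenvalue
  of $t$ on $H_1(S;\Q)$. Write $G\cap N_1=N_k$, and put $j=\gcd(k,e)$
  and $G'=GN_e$. Then $G'\cap N_1=N_j$, and $G/N_k\cong G'/N_j$ is
  finite. By the choice of $e$, the polynomial $(t^k-1)/(t^j-1)$ acts
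  invertibly on $H_1(S;\Q)$. Hence $H_1(N_k;\Q)\to H_1(N_j;\Q)$ is an
  isomorphism. Taking coinvariants, so is $H_1(G;\Q)\to H_1(G';\Q)$.
  The map on $H_2(-;\Q)$ is onto because the index is finite. By
  Lemma~\ref{basic}(3), $G$ and $G'$ have the same Malcev completion.
  But $G'$ contains the fixed finite index subgroup $N_e$, so there
  are only finitely many possibilities for it. This contradicts the
  choice of the $G_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  In case (2), $\Gamma$ has a torsion-free subgroup of finite index.
  Apply Lemma~\ref{lqc} and Theorem~\ref{criterion}.

  In case (1) we use the following consequences of geometrization and
  of the theorems of Agol and Wise \cite{Ago13,Wis21}; see
  \cite{AFW15}. The group $\Gamma$ is virtually special. It has a
  finite index subgroup which is a finite free product, each factor
  being either the fundamental group of a closed orientable fibered
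  hyperbolic three-manifold or a torsion-free convex cocompact
  Kleinian group of infinite covolume. Factors of the second kind are
  locally quasiconvex, by Thurston (see \cite[\S1]{KW04}). By
  Lemmas~\ref{lqc} and~\ref{fibered} the free product is rank-finite,
  and Theorem~\ref{criterion} applies.
\end{proof}

\section{Remarks}

When $\Gamma$ is free there are no rigid leaves. The induction can
then be run on the first Betti number, and the proof of
Theorem~\ref{counting} reduces to Lemma~\ref{filtered} and Stallings'
theorem. The well-ordering is needed for a rigid leaf whose images
keep the full Betti number of the chain. Because of it, our proof
gives no explicit value for $D(\Gamma,n)$.

We make no claim about arbitrary hyperbolic groups, or about
hyperbolic three-manifolds with cusps. Rank-finiteness is used in an
essential way in Step~1 of the proof of Theorem~\ref{criterion}. Cusps
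give limit groups which split over noncyclic abelian groups, and an
HNN extension over such a group adds more relations than generators,
so the proof of Lemma~\ref{children} does not apply.

\end{document}
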